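\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Lif}{\mathrm{Lif}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fk}{\mathfrak k}
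\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}

\title{Strong functoriality for $G_2$ and the $\gamma$-factors of $G_2\times\GL_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction}

In \cite{GS1}, Gan and Savin define local factors $\gamma(s,\pi\times\rho,\psi)$ for $G_2\times\GL_r$ by lifting $\pi$ to a representation $\Lif(\pi)$ of $\GL_7$ and taking a Rankin--Selberg factor. They prove that over $p$-adic fields these factors are multiplicative, that they enter a global functional equation, and that no other system of factors does both. Their functional equation is subject to three restrictions. The number field must be totally real, the cuspidal representation must be spherical at the split real places, and one of its exceptional theta lifts must be nonzero. They leave open whether it holds for all cuspidal representations.

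We remove all three restrictions by proving something stronger. Theorem \ref{T:lift} says that for every automorphic representation $\Pi$ of every form of $G_2$ over every number field,
\[ \Lif(\Pi)=\otimes_v\Lif(\Pi_v) \]
is an automorphic representation of $\GL_7$. No place is excepted, and CAP representations are included. Theorem \ref{T:gamma} draws the consequences:
\begin{itemize}
\item \emph{Functional equation}: the factors of Gan and Savin give the functional equation of $L^S(s,\Pi\times\Sigma)$ for all $\Pi$ and all cuspidal $\Sigma$.
\item \emph{Poles}: the complete $L$-function, formed from the local parameters of $\Pi$ at all places, has finitely many poles. It is entire unless $\Sigma$ is, up to a twist by $|\det|^z$, one of at most seven representations.
\item \emph{Uniqueness}: the characterization extends to the archimedean fields, including the compact real form.
\end{itemize}

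Let us compare this with earlier work. For globally generic $\Pi$, a weak lift to $\GL_7$ comes from \cite{GRS1} and \cite{CKPS}. Gan, Shin and Takanashi \cite{GST}, following \cite{Ga}, use triality to lift every discrete representation of split $G_2$ weakly to $\GL_8$, and they raise the problem of splitting off a trivial summand. A weak lift yields a functional equation whose local factors belong to the lift; it does not say that they are the factors of $\Pi_v$. Moreover, a lift to $\GL_8$ expresses $L(s,\Pi\times\Sigma)$ only as a quotient, with a possible pole at each zero of $L(s,\Sigma)$. Archimedean multiplicativity, also left open in \cite{GS1}, was settled in \cite{Ind}; we include the short argument needed here.

The proof has three steps. In \S\ref{S:trace} we compare the trace formulas used in \cite{GST}, keeping track of a filtration on the characters at each ramified place. The filtration is modelled on arguments of Arthur \cite[\S2.2, \S3.5]{Ar} and M{\oe}glin \cite{Mo}, and the main local input is Takanashi's character identities \cite{T1}. In \S\ref{S:descent} we show that a generic lift without a trivial summand would be an adjoint lift from $\GL_3$, which \cite{T2} and \cite{Se1,Se2} rule out. This uses the descent method of Ginzburg, Rallis and Soudry \cite{GRS2}, carried out in $E_8$. Its closest precedent is the descent in $E_7$ of Hundley and Liu \cite{HL}. In \S\ref{S:end} we turn the information from the filtration into automorphy.

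We use the stable twisted trace formula \cite{MW3} and Arthur's classification \cite{Ar}, which are unconditional by \cite{AGIKMS,HD}. These last two papers, like \cite{Ga,GST,T1,T2}, are cited as preprints.

\section{\bf $\gamma$-Factors for $G_2\times\GL_r$}

In this section we state the main results and deduce the properties of the $\gamma$-factors from the lifting theorem.

\subsection{\bf Recollection of \cite{GS1}}
Let $F$ be a local field of characteristic $0$ and $G$ the automorphism group of an octonion $F$-algebra. We write $G_2$ for the split form. An irreducible representation $\pi$ of $G(F)$ has an $L$-parameter $\phi_\pi$, by Langlands if $F$ is archimedean and by \cite{GS2} otherwise. The representation $\Lif(\pi)$ of $\GL_7(F)$ has parameter $\std\circ\phi_\pi$. For an irreducible representation $\rho$ of $\GL_r(F)$ one sets
\[ \gamma(s,\pi\times\rho,\psi)=\gamma(s,\Lif(\pi)\times\rho,\psi)=\gamma(s,(\std\circ\phi_\pi)\otimes\phi_\rho,\psi), \]
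and likewise for $L$ and $\epsilon$. Our convention is $\gamma(s,\phi,\psi)=\epsilon(s,\phi,\psi)L(1-s,\phi^\vee)/L(s,\phi)$.

\subsection{\bf Two orders on parameters}
For parameters $\phi,\phi'$ of $\GL_n(F)$, write $\phi\le\phi'$ if the irreducible representation with parameter $\phi'$ is a constituent of the standard representation with parameter $\phi$. Equivalently, the orbit attached to $\phi$ lies in the closure of the orbit attached to $\phi'$; see \cite{Z} and \cite[Cor.~1.25]{ABV}. We need three properties.
\begin{itemize}
\item[(O1)] $\phi\le\phi'$ if and only if $\phi\oplus\rho\le\phi'\oplus\rho$.
\item[(O2)] If $\phi\le\phi'$, then $\phi\otimes\rho\le\phi'\otimes\rho$ and $\wedge^2\phi\le\wedge^2\phi'$. Also $\gamma(s,\phi,\psi)=\gamma(s,\phi',\psi)$, and $L(s,\phi')/L(s,\phi)$ is entire.
\item[(O3)] Let $F$ be $p$-adic. Among the parameters with a given infinitesimal parameter (that is, cuspidal support), the one without monodromy is the least and the generic one is the greatest.
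\end{itemize}
For (O1), note that the orbits are isomorphism classes of representations of Dynkin quivers, compatibly with direct sums. They classify graded nilpotent operators if $F$ is $p$-adic, pairs of flags if $F=\C$, and a flag with two complementary subspaces if $F=\R$. For such quivers the closure order is given by inequalities between dimensions of Hom spaces \cite{Bo}, and these are additive. The first part of (O2) holds because morphisms of dual groups preserve closure relations. The second is Godement--Jacquet theory \cite{Ja}. Property (O3) is in \cite{Z}.

If $\phi=\bigoplus\phi_i|\cdot|^{e_i}$ with $\phi_i$ bounded and $e_i\in\R$, put $\|\phi\|^2=\sum e_i^2\dim\phi_i$. For $p$-adic $F$, write $\phi\preceq\phi'$ if either $\phi=\phi'$, or the two have the same infinitesimal parameter and $\|\phi'\|<\|\phi\|$. For archimedean $F$, let $\preceq$ mean $\le$. In both cases $\preceq$ is a partial order satisfying (O1), and $\le$ implies $\preceq$.

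\begin{lemma}\label{L:std}
If $\pi$ is a constituent of a standard representation of $G(F)$ with parameter $\phi$, then $\std\circ\phi\preceq\std\circ\phi_\pi$.
\end{lemma}

\begin{proof}
If $F$ is archimedean, the orbit of $\phi$ lies in the closure of that of $\phi_\pi$ \cite[Cor.~1.25]{ABV}, and $\std$ preserves this relation. If $F$ is $p$-adic, the infinitesimal parameters agree by \cite[Prop.~2.3]{GS1}. Every constituent other than the Langlands quotient has a Langlands exponent of smaller norm \cite[XI.2.13]{BW}.
\end{proof}

\subsection{\bf The lifting and the characterization}
Let $k$ be a number field with adele ring $\A$, and let $G$ be the automorphism group of an octonion $k$-algebra.

\begin{thm}\label{T:lift}
For every irreducible automorphic representation $\Pi$ of $G(\A)$, the representation $\Lif(\Pi)=\otimes_v\Lif(\Pi_v)$ of $\GL_7(\A)$ is automorphic.
\end{thm}

By \cite{La}, this means that $\Lif(\Pi)$ is a constituent of an induced representation $\nu_1\times\dots\times\nu_l$ with each $\nu_j$ cuspidal.

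\begin{thm}\label{T:gamma}
The factors $\gamma(s,\pi\times\rho,\psi)$, taken over all local fields of characteristic $0$ and all forms of $G_2$, have the following properties.

\noindent (i) If $\pi$ is a subquotient of the representation induced from an irreducible representation $\tau$ of a proper Levi subgroup, then
\[ \gamma(s,\pi\times\rho,\psi)=\gamma(s,(\std\circ\phi_\tau)\otimes\phi_\rho,\psi). \]
If $\rho$ is a subquotient of $\rho_1\times\rho_2$, the factor of $\pi\times\rho$ is the product of those of $\pi\times\rho_1$ and $\pi\times\rho_2$. Replacing $\psi(x)$ by $\psi(ax)$ multiplies the factor by $\omega_\rho(a)^7|a|^{7r(s-1/2)}$.

\noindent (ii) Let $\Pi$ be an irreducible automorphic representation of $G(\A)$, $\Sigma$ a cuspidal representation of $\GL_r(\A)$, and $\psi$ a nontrivial character of $k\backslash\A$. Let $S$ be a finite set of places, containing the archimedean ones, outside which all three are unramified. Then $L^S(s,\Pi\times\Sigma)$ is meromorphic on $\C$, and
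\[ L^S(s,\Pi\times\Sigma)=\prod_{v\in S}\gamma(s,\Pi_v\times\Sigma_v,\psi_v)\cdot L^S(1-s,\Pi\times\Sigma^\vee). \]

\noindent (iii) The complete function $L(s,\Pi\times\Sigma)=\prod_vL(s,\Pi_v\times\Sigma_v)$ has finitely many poles and satisfies
\[ L(s,\Pi\times\Sigma)=\epsilon(s,\Pi\times\Sigma)L(1-s,\Pi\times\Sigma^\vee). \]
It is entire unless $\Sigma^\vee\cong\nu_j|\det|^z$ for some $j$ and $z$. In particular it is entire for $r\ge8$.

The factors are uniquely characterized by (i) together with (ii) for cuspidal $\Pi$.
\end{thm}

\noindent{\bf Remark:} If the $\nu_j$ are unitary, then $\nu_1\times\dots\times\nu_l$ is irreducible, so that $\std\circ\phi_{\Pi_v}=\bigoplus_j\phi_{\nu_{j,v}}$ at every place, monodromy included. One cannot ask for this equality in general, because nearly equivalent CAP representations can have different local parameters.

\subsection{\bf Proof of Expected Properties}
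For $p$-adic $F$, multiplicativity is in \cite[Thm.~2.4]{GS1}. For archimedean $F$, the representation $\pi$ in (i) is a constituent of a standard representation with parameter $\phi_\tau$, so Lemma \ref{L:std} and (O2) apply. Multiplicativity in $\rho$ follows from (O2) in the same way. The dependence on $\psi$ follows from $\det\circ\,\std=1$.

Now assume Theorem \ref{T:lift}. The $\nu_{j,v}$ are generic, hence equal to their standard representations. Therefore
\begin{equation}\label{E:ineq}
\textstyle\bigoplus_j\phi_{\nu_{j,v}}\le\std\circ\phi_{\Pi_v}\qquad\text{for all }v,
\end{equation}
with equality outside $S$ by (O3). By (O2), $\gamma(s,\Pi_v\times\Sigma_v,\psi_v)=\prod_j\gamma(s,\nu_{j,v}\times\Sigma_v,\psi_v)$ for all $v$, and $L(s,\Pi\times\Sigma)$ is an entire function times $\prod_jL(s,\nu_j\times\Sigma)$. So (ii) and (iii) follow from Rankin--Selberg theory.

\subsection{\bf Proof of Uniqueness}
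Property (i) determines the factors for nonsupercuspidal $\pi$ over $p$-adic fields. By the subrepresentation theorem it also determines them for split $G_2$ over $\R$ and $\C$. In the remaining cases it lets us choose $\psi$ freely, and take $\rho$ supercuspidal, or a character if $F=\R$.

Let $\pi$ be supercuspidal, and choose $k$ with $k_{v_0}=F$. Form a Poincar\'e series on $G_2(\A)$ from a matrix coefficient at $v_0$, the unit of the spherical Hecke algebra at the other finite places, and a function of small support at infinity. It produces a cuspidal $\Pi$ with $\Pi_{v_0}=\pi$ that is unramified at the other finite places. Globalize $\rho$ likewise. Every factor in (ii) except the one at $v_0$ is already determined, hence so is that one.

Finally let $\pi$ be a representation of the compact real form. It is the archimedean component of an automorphic representation of the anisotropic form over $\Q$, and $\rho$ is the archimedean component of a Hecke character. All finite factors are now determined, so (ii) applies again. \qed

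\section{\bf Comparison of Trace Formulas}\label{S:trace}

In this section we construct a lift to $\GL_8$ and control it at every place.

\subsection{\bf Local transfer}
Let $X=\PGSO_8$ be split and $\tilde X=X\rtimes\theta$, where $\theta$ is a pinned triality. The proper elliptic endoscopic groups of $G$ are $\SO_4$ and $\PGL_3$. The elliptic endoscopic groups of $\tilde X$ are $G_2$, $\SO_4$ and $\SL_3$ \cite[Prop.~3.2]{Ga}. All their dual groups map to $\Spin_8(\C)$, hence to $\GL_8(\C)$. This composite is $1\oplus\std$ on $G_2(\C)$ and $\Ad$ on $\PGL_3(\C)$.

An irreducible or standard representation of any of these groups over $F$ therefore has an $8$-dimensional parameter, which we call its \emph{type}. For $X$ we define it as Arthur's parameter of any constituent of the pullback to $\SO_8$; see \cite{Xu}.

Lemma \ref{L:std} holds, with the same proof, for all these groups and for quasi-split $\SO_{2n}$. The required compatibility with cuspidal support is clear in type $A$ and is due to M{\oe}glin for $\SO_{2n}$; see \cite{Mo} and \cite[\S7]{DHKM}. Consequently the irreducible characters of type $\succeq\phi$ and the standard characters of type $\succeq\phi$ span the same space. We denote it by $\cD(\phi)$, whatever the group. On $\tilde X$ we use twisted characters.

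Write $S_\phi$ for the stable standard character attached to a parameter $\phi$. We use the following known results.
\begin{itemize}
\item[(T1)] On $G_2$, $\SO_4$, $\PGL_3$ and $\SL_3$, the $S_\phi$ form a basis of the stable virtual characters.
\item[(T2)] The transfer of $S_\phi$ from $G_2$, $\SO_4$ or $\PGL_3$ to $G$, or from $G_2$ or $\SO_4$ to $\tilde X$, is a combination of standard characters of the same type as $\phi$. The same holds from $\SL_3$ to $\tilde X$ if $\phi$ factors through a proper Levi subgroup.
\item[(T3)] Distinct parameters of $G_2$ have distinct types, and the transfer of each $S_\phi$ from $G_2$ to $\tilde X$ is nonzero.
\end{itemize}

For tempered $\phi$, the first sentence of (T2) is part of the first main theorem of \cite{T1} over $p$-adic fields, and is due to Shelstad \cite{She} and Mezo \cite{Me} over archimedean fields. The rest of (T2) follows because transfer commutes with parabolic induction \cite[Lemma 1.8]{GST}; on a proper twisted Levi subspace, $\theta$ only permutes three copies of $\GL_1$ or $\GL_2$ \cite[\S3.3]{Ga}. For (T3) see \cite[\S2]{T1} and \cite[Prop.~19.2]{T2}.

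Statement (T1) is classical except for $p$-adic $G_2$; compare \cite[\S14]{T2}. There it reduces to elliptic tempered characters, among which the stable ones are orthogonal to the transfers from $\SO_4$ and $\PGL_3$; see \cite{Ar2} and \cite[Ch.~XI]{MW3}. Modulo these transfers and induced characters, the identities of \cite{T1} show that the tempered characters are spanned by the $S_\phi$ with $\phi$ discrete.

\begin{lemma}\label{L:packet}
Let $\Psi$ be a local Arthur parameter of $\SO_8$, with associated $8$-dimensional $L$-parameter $\phi_\Psi$. Every irreducible constituent of a member of its packet has type $\succeq\phi_\Psi$.
\end{lemma}

\begin{proof}
Expand the twisted character of the representation of $\GL_8$ attached to $\phi_\Psi$ in twisted standard characters. Only parameters $\ge\phi_\Psi$ occur. By \cite[\S2.2]{Ar}, the stable character of $\Psi$ is thus a combination of $S_\phi$ with $\phi\ge\phi_\Psi$. The same holds on each endoscopic group $\SO_{2a}\times\SO_{2b}$ through which $\Psi$ factors. Hence all the virtual characters $\sum_\pi\langle s_\Psi x,\pi\rangle\,\mathrm{tr}\,\pi$ of \cite[Thm.~2.2.1]{Ar} lie in $\cD(\phi_\Psi)$. By Fourier inversion, so does the sum of the members with a given character of the component group. This sum has nonnegative coefficients, which proves the claim for bounded $\Psi$. The general case follows by parabolic induction, which takes a standard character to a sum of standard characters of the same type.
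\end{proof}

\subsection{\bf The global identities}
An \emph{orthogonal parameter} is a self-dual formal sum $\Psi=\boxplus_i\mu_i[d_i]$ of degree $8$, with $\mu_i$ unitary cuspidal, in which the summands of symplectic type have even multiplicity. We identify it with an isobaric representation through
\[ \mu[d]=\mu|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\mu|\cdot|^{(1-d)/2}, \]
and write $\phi_{\Psi_v}$ for its local $L$-parameters. It is \emph{generic} if all $d_i=1$. It is determined by almost all of its Satake parameters \cite{JS}.

Let $\Pi$ be a cuspidal representation of $G(\A)$, and let $c$ be its family of Satake parameters outside a large finite set $S$. In $\GL_8(\C)$, each $c_v$ has eigenvalues
\begin{equation}\label{E:shape}
a_1,\ a_2,\ a_3,\ a_1^{-1},\ a_2^{-1},\ a_3^{-1},\ 1,\ 1\qquad\text{with }a_1a_2a_3=1.
\end{equation}
By Mui\'c's classification \cite{Mu}, the unramified representation with $(a_1,a_2,a_3)=(q_v,q_v,q_v^{-2})$ is not unitary. Hence
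\begin{equation}\label{E:53}
c\text{ is not the family of }1[5]\boxplus1[3].
\end{equation}

Take the parts of the stabilized trace formulas \cite[Ch.~X]{MW3} belonging to $c$ and to the infinitesimal character of $\Pi$. Writing $\Tr$ for transfer, they read
\begin{align}
I^G_c&=\Tr S^{G_2}_c+\iota_1\Tr S_c^{\SO_4}+\iota_2\Tr S_c^{\PGL_3},\label{E:TF1}\\
I^{\tilde X}_c&=\iota_3\Tr S^{G_2}_c+\iota_4\Tr S_c^{\SO_4}+\iota_5\Tr S_c^{\SL_3},\label{E:TF2}
\end{align}
with $\iota_j>0$. The terms are formal combinations of characters of the groups over $k_S$. Each has finitely many summands once the restrictions of the types to inertia are fixed, so linear independence of characters applies. The distribution $I^G_c$ is the trace on the discrete spectrum plus terms coming from proper Levi subgroups.

For the groups $H$ of type $A$, the proper elliptic endoscopic groups are tori, and transfer from them is given by automorphic induction \cite{LL,HS}. So every character in $S^H_c$ is a constituent of the restriction of an automorphic representation $\sigma$ of $\GL_3$, or $\tau_1\otimes\tau_2$ of $\GL_2\times\GL_2$, that is unitarily induced from the discrete spectrum. For $H=\PGL_3$, $\SO_4$ and $\SL_3$ respectively, $c$ is then the family of the orthogonal parameter
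\begin{equation}\label{E:small}
1\boxplus1\boxplus\sigma\boxplus\sigma^\vee,\qquad 1\boxplus\Ad(\tau_1)\boxplus(\tau_1\boxtimes\tau_2),\qquad \Ad(\sigma).
\end{equation}
The first two lifts are compatible with the local parameters at every place \cite{GJ,Ra}, and so is the third if $\sigma$ is not cuspidal. For cuspidal $\sigma$, the weak lift $\Ad(\sigma)$ exists \cite[Cor.~3.11]{GST}. It is generic, and any character that it contains has order $3$ \cite[Thm.~1.2]{Ga}. The proper Levi subgroups of $G_2$ are Levi subgroups of $\SO_4$, so they give parameters of the second kind.

We need two more results.
\begin{itemize}
\item[(V1)] (Takanashi \cite[Thm.~19.1]{T2}.) If $\sigma$ is cuspidal, $\Ad(\sigma)$ contains no character, and $c$ is the family of $\Ad(\sigma)$, then $S^{G_2}_c=0$.
\item[(V2)] (Segal \cite{Se1,Se2}.) If $\pi$ is a cuspidal representation of split $G_2$ and $\chi$ is a Hecke character of order $3$, then $L^S(s,\pi\times\chi)$ is holomorphic at $s=1$.
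\end{itemize}
For (V2), a pole would give, through the integral of \cite{Se1}, a pole at $s=1/2$ of the Heisenberg Eisenstein series on a quasi-split $\Spin_8$. By \cite{Se2} this requires $\chi^2=1$.

\begin{lemma}\label{L:notadj}
Suppose that $c$ is the family of a generic orthogonal parameter $\Psi$ not containing $1$. Then $\Psi$ contains no character of order $3$, and $\Psi\ne\Ad(\sigma)$ for every cuspidal $\sigma$.
\end{lemma}

\begin{proof}
Since $\Psi$ does not contain $1$, the family $c$ comes from neither $\SO_4$, nor $\PGL_3$, nor a proper Levi subgroup. So \eqref{E:TF1} and the existence of $\Pi$ give $S_c^{G_2}\neq0$. The same identity for the split group then gives a discrete representation $\pi$ of $G_2(\A)$ with family $c$, and $\pi$ must be cuspidal. If $\Psi$ contained a character $\chi$ of order $3$, then
\[ L^S(s,\pi\times\chi^{-1})=L^S(s,\Psi\otimes\chi^{-1})/L^S(s,\chi^{-1}) \]
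would have a pole at $1$, contrary to (V2). The second assertion now follows from (V1).
\end{proof}

\subsection{\bf The lift to $\GL_8$}

\begin{prop}\label{P:GL8}
There is an orthogonal parameter $\Psi$ with family $c$ such that
\[ \phi_{\Psi_v}\preceq1\oplus\std\circ\phi_{\Pi_v}\qquad\text{for every place }v. \]
\end{prop}

\begin{proof}
If $c$ is the family of an orthogonal parameter $\Psi$, let $\cD$ consist of the formal combinations of characters whose type is $\succeq\phi_{\Psi_v}$ at each $v\in S$. If not, put $\cD=0$.

A representation occurring in $I^{\tilde X}_c$ is a constituent of one induced from the discrete spectrum of a Levi subgroup of $X$. Pull the inducing representation back to the Levi subgroup of $\SO_8$, as in \cite{Xu}, and apply \cite[Thm.~1.5.2]{Ar}. This produces $\Psi$, and Lemma \ref{L:packet} shows that $I^{\tilde X}_c\in\cD$. By \eqref{E:small}, the space $\cD$ also contains $S_c^{\SO_4}$, $S_c^{\PGL_3}$ and the Levi terms of $I^G_c$. By (T1) and (T2) it contains the transfers of the first two.

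Suppose that $\sigma$ contributes to $S_c^{\SL_3}$. It is not cuspidal by Lemma \ref{L:notadj}, and not one-dimensional by \eqref{E:53}. So it is unitarily induced from $\GL_2\times\GL_1$, and $S_c^{\SL_3}\in\cD$. At a finite place, the infinitesimal parameter of $\sigma_v$ is reducible with real exponents in $[-1/2,1/2]$, so it is not that of a discrete parameter. At archimedean places $\SL_3$ has no discrete parameters. Thus (T2) applies to every term, and $\Tr S_c^{\SL_3}\in\cD$.

By \eqref{E:TF2}, the transfer of $S_c^{G_2}$ to $\tilde X$ lies in $\cD$. Expand $S_c^{G_2}$ in the products $\otimes_{v\in S}S_{\phi_v}$. By (T2) and (T3), the transfers of these products are nonzero combinations of standard characters, of pairwise distinct types. Hence $S_c^{G_2}\in\cD$. By \eqref{E:TF1}, the trace on the $c$-part of the discrete spectrum of $G$ lies in $\cD$. It contains the character of $\Pi_S$ with positive coefficient. So $\Psi$ exists and the inequality holds on $S$, which can be taken to contain any given place.
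\end{proof}

\section{\bf A Descent in $E_8$}\label{S:descent}

The aim of this section is the following proposition. For elliptic noncuspidal $\Psi$, it is proved case by case in \cite[\S\S4--5]{T2}, where the cuspidal case is left as a conjecture.

\begin{prop}\label{P:descent}
Let $\Psi=\tau_1\boxplus\dots\boxplus\tau_m$ be a generic orthogonal parameter, almost all of whose Satake parameters have the shape \eqref{E:shape}. If no $\tau_i$ is a character of order $1$ or $3$, then $\Psi=\Ad(\sigma)$ for a cuspidal representation $\sigma$ of $\GL_3(\A)$.
\end{prop}

Let $E$ be the split group of type $E_8$, with Lie algebra $\g$. We identify roots with coroots, and $\g$ with its dual. Take a basis $\varepsilon_1,\dots,\varepsilon_8$ with $(\varepsilon_i,\varepsilon_j)=\delta_{ij}-1/9$. The positive roots are the $\varepsilon_i-\varepsilon_j$ with $i<j$, the sums of three or of six distinct $\varepsilon_i$, and the $\varepsilon_i+\sum_j\varepsilon_j$. Define $\varpi$ by $(\varepsilon_i,\varpi)=1/3$, so that $(\varpi,\varpi)=8$. We call $(\beta,\varpi)$ the \emph{level} of $\beta$.

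Let $P=MN$ be the parabolic subgroup defined by $\varpi$. The centre of $M$ is $\mathbb G_m$, with quotient $\PGL_8$. In the dual Lie algebra, $\SL_8(\C)$ acts on the levels $1,2,3$ by $\wedge^3,\wedge^6,\wedge^1$.

Facts about particular nilpotent orbits are taken from the tables in \cite{Ca,Dy,So}. The Dynkin index $(h,h)/2$ of an orbit with neutral element $h$ does not increase on passing to an orbit in its closure.

\subsection{\bf A residual representation}
Let $n_i$ be the degree of $\tau_i$. Since $\Psi$ has trivial central character, $\tau=\otimes\tau_i$ defines a cuspidal representation of a Levi subgroup $L\subset M$. The restriction of a root to the $m$-dimensional space $\mathfrak a_L^*$ is a tuple $\beta=(b_1,\dots,b_m)$, where $b_i$ counts the $\varepsilon$'s in the $i$-th block. For restricted roots of level $1$,
\begin{equation}\label{E:inner}
\textstyle(\beta,\beta')=\sum_ib_ib_i'/n_i-1.
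\end{equation}

Let $r_\beta$ be the corresponding piece of the dual Lie algebra. For indivisible $\beta$ and $z=(\lambda,\beta)$, the global rank one intertwining operator is a product of local operators at $S$, which vanish identically at no point, and of
\[ \prod_{j\ge1}L^S(jz,\tau,r_{j\beta})/L^S(1+jz,\tau,r_{j\beta}). \]
Call $\beta$ \emph{singular} if the global operator has a pole at $z=1$. In that case the pole is simple, and the reflection in $\beta$ lies in the Weyl group of $L$ and fixes $\tau$ \cite[IV.3.11--12]{MW2}. This reflection therefore permutes the singular roots. Let $R_j$ be the set of singular roots of level $j$.

\begin{lemma}\label{L:roots}
The $\tau_i$ are pairwise distinct, $R_1$ is a basis of $\mathfrak a_L^*$, and $\varpi$ has positive coordinates in this basis.
\end{lemma}

\begin{proof}
For elements of the shape \eqref{E:shape} one has $c_v\otimes c_v\cong c_v\oplus\wedge^3c_v$; see \cite[\S2.3]{Ga}. So each eigenvalue of $c_v$ on the dual Lie algebra is a product of two eigenvalues of $c_v$. By \cite{LRS}, all $L^S(z,\tau,r_\beta)$ converge absolutely for $\mathrm{Re}\,z\ge2$. Hence, for $\beta$ of level $1$, the function $L^S(z,\tau,r_\beta)$ has at most a simple pole at $1$, and has one only if $\beta$ is singular.

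The local components of the $\tau_i$ have exponents in $(-1/2,1/2)$. For indivisible $\beta$ of level $0$, $2$ or $3$, the local integrals therefore converge for $\mathrm{Re}\,z\ge1$, and $\beta$ is singular exactly when $L^S(z,\tau,r_\beta)$ has a pole at $1$. Thus $R_0$ corresponds to the ordered pairs $i\neq j$ with $\tau_i\cong\tau_j$, and $R_3$ is empty. Now
\begin{equation}\label{E:cube}
L^S(z,\Psi,\wedge^3)=L^S(z,\Psi\times\Psi)/L^S(z,\Psi)
\end{equation}
has a pole of order $m+|R_0|$ at $1$. Hence $|R_1|\ge m+|R_0|$.

Let $R$ be the orbit of $R_0\cup R_1$ under the group generated by the reflections in these roots. It consists of singular roots, and it is a reduced root system. Indeed, the Cartan integers for a reflection in $R_1$ are differences of levels, while a reflection in $R_0$ swaps two coordinates.

Let $\mathfrak h$ be the reductive Lie algebra of rank $m$ with root system $R$, graded by level. Then $\dim\mathfrak h_1\ge\dim\mathfrak h_0$. Since $\mathfrak h_0$ has an open orbit on $\mathfrak h_1$, equality holds, $\mathfrak h$ is semisimple, and $2\varpi$ is the neutral element of a distinguished nilpotent element. As $\mathfrak h_3=0$, the Bala--Carter list shows that each simple factor is $A_1$ or $A_2$ with the principal grading, or $G_2$ with the subregular grading.

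Suppose that a factor $G_2$ occurs, with level zero root $(1,-1,0,\dots)$, so that $\tau_1\cong\tau_2$. Its four roots of level $1$ form a string, whose ends must be $(3,0,0,\dots)$ and $(0,3,0,\dots)$. These make an angle $2\pi/3$, so $n_1=3$ by \eqref{E:inner}. The $L$-function of the first end is then that of the central character $\omega_{\tau_1}$, and singularity forces $\omega_{\tau_1}=1$. The rest of $\Psi$ is orthogonal of degree $2$ with trivial central character, hence equal to $\chi\boxplus\chi^{-1}$.

So $m=4$, and $R$ has another simple factor. A level one root of that factor is orthogonal to both ends, so it is $(1,1,1,0)$ or $(1,1,0,1)$. Here too the local integrals converge, so $L^S(z,\tau_1\times\tau_2\chi^{\pm1})$ has a pole at $1$. Comparing central characters gives $\chi^3=1$, contrary to hypothesis. Hence $R_0$ is empty, $R_1$ is a base of $R$, and $\varpi$ is half the sum of the positive coroots.
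\end{proof}

\begin{lemma}\label{L:res}
There is an irreducible summand $\cE$ of the discrete spectrum of $E$, with cuspidal support $(L,\tau,\varpi)$, whose constant term along $P$ has a nonzero Whittaker coefficient on $M$.
\end{lemma}

\begin{proof}
Factor the operators $M(w,\lambda)$ into rank one operators. Near $\lambda=\varpi$, those of level $0$ are holomorphic by unitarity, and those of level $2$ or $3$ by convergence. So the only poles are simple poles along $(\lambda,\beta)=1$, for $\beta\in R_1$ with $w\beta<0$. The product
\[ \prod_{\beta\in R_1}\big((\lambda,\beta)-1\big)\cdot\mathrm{Eis}(\varphi,\lambda) \]
is therefore holomorphic at $\varpi$. The cuspidal exponents of its value there are of the form $w\varpi$ with $wR_1<0$. By Lemma \ref{L:roots} they are strictly negative combinations of the simple roots. So the value is square integrable \cite[I.4.11]{MW2}.

In the constant term along $P$, the part with central exponent $-\varpi$ comes from the single term with $w\varpi=-\varpi$. For this $w$, the operator $M(w,z\varpi)$ has a pole of order $m$ at $z=1$, by \eqref{E:cube}. So this part is the unitary Eisenstein series on $M$ attached to the $\tau_i^\vee$, formed with nonzero sections. Its Whittaker coefficient is a product of Jacquet integrals divided by $\prod_{i<j}L^S(1,\tau_i\times\tau_j^\vee)$, for some ordering of the $\tau_i$. It is nonzero for suitable $\varphi$, since the $\tau_i$ are distinct and unitary induction to $\GL_8$ is irreducible. Some irreducible summand inherits this property.
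\end{proof}

\subsection{\bf The unramified components}\label{SS:unr}
Let $v$ lie outside a large finite set, so that $F=k_v$ is unramified over $\Q_p$ with $p$ large. Let $T\subset\SL_8(\C)$ be the torus of diagonal elements \eqref{E:shape}. The roots trivial on $T$ form a Levi subsystem $D_4+A_2$, with simple roots
\[ \alpha_0=\varepsilon_7-\varepsilon_8,\quad\alpha_i=\varepsilon_i+\varepsilon_{i+3}+\varepsilon_8\ (i=1,2,3);\qquad\varepsilon_1+\varepsilon_2+\varepsilon_3,\quad\varepsilon_4+\varepsilon_5+\varepsilon_6. \]
The vector $\varpi$ lies in their span. It is $0$ on the branch node $\alpha_0$ and $1$ on the other five.

Let $\omega_i$ and $s_i$ be the fundamental weights and simple reflections of this $D_4$. The minimal representation $\Theta$ of $\PGSO_8(F)$ is unramified, and its wave front set is the closure of the minimal orbit $\cO$. Its Iwahori-fixed vectors form the reflection representation, and its normalized exponents are
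\begin{equation}\label{E:exp}
\lambda_0=-(\omega_1+\omega_2+\omega_3),\qquad s_1\lambda_0,\quad s_2\lambda_0,\quad s_3\lambda_0;
\end{equation}
see \cite{Sa,GS3}. Let $Q=M_0N_0$ be a parabolic subgroup of $E$ of type $D_4+A_2$, and let $\chi_v$ be the unramified character of $M_0(F)$ given by $c_v\in T$. Comparing Satake parameters, we see that $\cE_v$ is a subquotient of
\[ I_v=\Ind_Q^E\big((\Theta\boxtimes1)\otimes\chi_v\big). \]
By \cite[II.1.3]{MW1}, $\WF(I_v)$ lies in the closed set $\cW_v=\Ad E(F)\big(\overline\cO(F)+\n_0(F)\big)$.

For a rational multiple $Y$ of a cocharacter, write $\g^Y_j$ and $\g^Y_{\ge j}$ for the eigenspaces of $Y$ and their sums. For $x\in\g$, put $\psi_x(\exp u)=\psi(\langle x,u\rangle)$. If $\psi_x$ is a character of a unipotent group $\exp\fr$, we say that a local representation \emph{supports} $(\fr,x)$ when its $\psi_x$-coinvariants are nonzero. We say that $\cE$ supports $(\fr,x)$ when the corresponding Fourier coefficient is nonzero on $\cE$. In that case $I_v$ supports it too.

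The next lemma is a variant of \cite[I.11]{MW1}. It holds equally for the Levi subgroups of $E$.

\begin{lemma}\label{L:WF}
If a representation $\pi$ of $E(F)$ of finite length supports $(\g^Y_{\ge2},x)$ with $x\in\g^Y_{-2}$, then $x\in\WF(\pi)$.
\end{lemma}

\begin{proof}
Let $\eta=dY$ be a cocharacter, $\Lambda$ a Chevalley lattice graded by it, and $K_n=\exp p^n\Lambda$. Let $w$ be a $K_{n_0}$-fixed vector with nonzero image in the coinvariants. For large $j$, put $n=n_0+(2d-1)j$ and $x_j=p^{-2dj}x$. Then $\psi_{x_j}$ is a character of $K_n$. The vector $\eta(p^j)w$ is fixed by the factors of $K_n$ of $Y$-weight less than $2$, and it has nonzero image in the $(\g^Y_{\ge2},x_j)$-coinvariants. So its $\psi_{x_j}$-projection under $K_n$ is nonzero. By the local character expansion, $x_j+p^{-n}\Lambda$ meets $\WF(\pi)$. Rescaling, so does $x+p^{j-n_0}\Lambda$. Now let $j\to\infty$.
\end{proof}

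We shall also use the usual model of $E_8$ in $\R^4\oplus\R^4$. We place the $D_4$ of $M_0$ in the first summand. The roots in the second summand form a system $D_4'$, and the $A_2$ of $M_0$ permutes its first three coordinates. Every root outside $D_4\cup D_4'$ is a pair $(u,u')$ of minuscule weights of norm $1$.

The orbit $E_8(b_6)$ has dimension $220$ and is the only orbit of Dynkin index $88$. The centralizer of an $\mathfrak{sl}_2$-triple through $x\in E_8(b_6)$ is geometrically $S_3$. An involution in it has fixed algebra $\mathfrak{so}_{16}$, where $x$ has Jordan type $(9,7)$. The subgroup of order $3$ has fixed algebra $\mathfrak e_6+\mathfrak{sl}_3$, where $x$ has type $E_6(a_1)+A_2$. A rational triple through $x$ thus determines a rational form $G'_x$ of $\SL_3$.

\begin{lemma}\label{L:split}
The set $\cW_v$ lies in the Zariski closure of $E_8(b_6)$. If $x\in\cW_v$ has type $E_8(b_6)$, then $G_x'$ is split over $F$.
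\end{lemma}

\begin{proof}
Put $u_1=(1,0,0,0)$, $u_2=\frac12(-1,1,-1,1)$ and $u_3=-u_1-u_2$. The roots $(u_i,u_i)$ and their orthogonal complement define a split subalgebra $\mathfrak{sl}_3+\mathfrak e_6$. The roots that it shares with $M_0$ form an $A_2$ inside $D_4\cap E_6$. Inducing a root vector of this $A_2$ to $\mathfrak e_6+\mathfrak{sl}_3$ gives an element $x_0\in\cO(F)+\n_0(F)$ that is subregular in $\mathfrak e_6$ and regular in $\mathfrak{sl}_3$. So $x_0\in E_8(b_6)$, and $G'_{x_0}$ is split. The orbit of $E$ induced from $\cO$ has dimension $10+2\dim\n_0=220$, so it is $E_8(b_6)$.

We claim that no involution $s$ of $S_3$ lies in $Q$. The centralizer of $(9,7)$ in $\mathfrak{so}_{16}$ has dimension $14$. If $s\in Q$, we may conjugate it into $M_0$. The centralizer of $x_0$ in $\g^s$ then has dimension at least that of the centralizer in $\mathfrak m_0^s$ of the $\cO$-component of $x_0$. The centre of $\mathfrak m_0$ contributes $2$ to this, and $\mathfrak{sl}_3^s$ at least $4$. The algebra $\mathfrak{so}_8^s$ is $\mathfrak{so}_8$, $\mathfrak{gl}_4$ or $\mathfrak{sl}_2^4$, in which an element of $\cO$ is conjugate to a root vector, so it contributes $18$, $10$ or $10$. The total is at least $16$, which proves the claim.

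We may assume $x\in\cO(F)+\n_0(F)$. By \cite[Thm.~1.3]{LS}, $x=\Ad(q)x_0$ for some $q\in Q(\overline F)$, and $Q$ contains the connected centralizer of $x_0$. So we may choose $q$ to match rational triples through $x_0$ and $x$. The Galois cocycle of $q$ takes values in $Q\cap S_3$, which by the claim lies in the centre of $G'_{x_0}$. Hence $\Ad(q):G'_{x_0}\to G'_x$ is defined over $F$.
\end{proof}

\subsection{\bf Exchange of roots}
We use the root exchange of \cite{GRS2} in the form given to it by Gomez, Gourevitch and Sahi \cite{GGS}. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with centralizer $\g'$. Let $Z\in\g'$ be a cocharacter such that $h$ has even eigenvalues on $\g^Z_0$, and let $\n'$ be the part of $\g'$ on which $Z$ is positive.

For $t>0$ put $Y_t=h+tZ$ and $\fv_t=\g^{Y_t}_{>1}+\n'$. Split $\fw_t=\g_1^{Y_t}$ as $\fw_t^+\oplus\fw_t^-$ by the sign of $Z$, and put
\[ \fr_t^\pm=\fv_t+\fw_t^\pm,\qquad\fk_t=\g^f\cap\fw_t\cap\g^h_{<0},\qquad\fk_t^*=\g^e\cap\g_{-1}^{Y_t}\cap\g^h_{>0}, \]
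where $\g^e$ and $\g^f$ are centralizers. Then $\fw_t=0$ for all but finitely many $t$, and $\fr_t^\pm=\fv_{t\pm\epsilon}$ for small $\epsilon>0$. The spaces $\fk_t$ and $\fk_t^*$ are dual. Write $\fv_\epsilon$ and $\fv_\infty$ for $\fv_t$ with $t$ small and large. Call $y\in\g$ \emph{admissible at $t$} if its $Y_t$-weights exceed $-2$ and it is orthogonal to $[\n',\fv_t+\fw_t]$.

\begin{lemma}\label{L:exch}
Let $\pi$ be $\cE$ or $I_v$, and let $y$ be admissible at $t$.

\noindent (i) $\pi$ supports $(\fr_t^-,f+y)$ if and only if it supports $(\fr_t^+,f+y+y')$ for some $y'\in\fk_t^*$.

\noindent (ii) Put $J(\fr)=(I_v)_{\exp\fr,\psi_f}\otimes|\det_\fr|^{-1/2}$, a module for the centralizer of $e,h,f,Z$. If $I_v$ supports no $(\fr_t^+,f+y')$ with $0\ne y'\in\fk_t^*$, then $J(\fr_t^+)\cong J(\fr_t^-)\otimes|\det_{\fk_t}|^{-1/2}$.
\end{lemma}

\begin{proof}
Expanding along $\fk_t$, we see that $\pi$ supports $(\fr_t^-,f+y)$ if and only if it supports $(\fr_t^-+\fk_t,f+y+y')$ for some $y'$. Put $\mathfrak c=\fv_t+\fk_t$ and $\mathfrak d=\fv_t+\fw_t$. By weights and admissibility, $f+y+y'$ is orthogonal to $[\mathfrak d,\mathfrak c]$. On $\mathfrak d/\mathfrak c=\fw_t/(\fw_t\cap\g^f)$ it induces the nondegenerate form $\langle f,[\cdot,\cdot]\rangle$. So we have a Heisenberg group, in which $\fr_t^-+\fk_t$ and $\fr_t^+$ define complementary Lagrangians.

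For either Lagrangian, the extensions to it of the character of $\exp\mathfrak c$ are all conjugate under the rational points of $\exp\mathfrak d$. So either one is supported exactly when $(\mathfrak c,f+y+y')$ is. This proves (i).

In (ii), the group $\exp\fk_t$ acts trivially on $J(\fr_t^-)$, since no nontrivial character occurs. By the Stone--von Neumann theorem, the normalized coinvariants for the two Lagrangians are isomorphic. This gives the formula.
\end{proof}

\subsection{\bf Nonvanishing of the descent}
The first step raises a nilpotent orbit, in the manner of \cite{JLS}.

\begin{lemma}\label{L:b6}
There is a rational triple with nilpotent element $x\in E_8(b_6)$ and neutral element $Y$ such that $\cE$ supports $(\g^Y_{\ge2},x)$.
\end{lemma}

\begin{proof}
Take $(e,h,f)$ principal in $\mathrm{Lie}(M)$, and $Z=\varpi$. The $h$-weights have the parity of the level. The algebra $\g'$ is $\mathfrak{sl}_2$, with coroot $\varpi$ and root spaces in levels $\pm2$. By Lemma \ref{L:res}, $\cE$ supports $(\fv_\infty,f)$. By Lemma \ref{L:exch}(i) it supports $(\fv_\epsilon,f)$. So the Fourier--Jacobi coefficient of $\cE$ attached to $f$ is nonzero.

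The Lagrangian $\mathfrak y=\g_1^h\cap\g^Z_{>0}$ has six dimensions in level $1$ and one in level $3$. So $\SL_2\to\mathrm{Sp}(\g_1^h)$ has Dynkin index $6+9=15$. This is odd, and the Fourier--Jacobi coefficient is therefore a genuine function on the nontrivial double cover of $\SL_2(\A)$.

Suppose that $\cE$ supports no $(\fv_\epsilon,f+y)$ with $y\ne0$ in the negative root space of $\g'$. Then the coefficient along $(\g^h_{\ge2}+\mathfrak y,f)$ is left invariant under $\exp\n'(\A)$. Unfolding the theta series with respect to $\mathfrak y$, we find that the Fourier--Jacobi coefficient is too. It is also left invariant under $\SL_2(k)$. These two groups generate a subgroup containing the kernel of the cover, which is impossible for a nonzero genuine function.

So some such $y$ exists. It is admissible for $t<1$. A lowest weight vector of $h$-weight $-j<0$ and level $\ell>0$ lies in $\fk_t$ for $t=(j+1)/\ell$. This exceeds $1$, since $j\ge1$, $j\geq2$, $j=7$ for $\ell=1,2,3$ respectively. Hence $\cE$ supports $(\fr_1^-,f+y)$. Put $x=f+y$ and $Y=h+\varpi$. As $Y$ has even eigenvalues, $\fr_1^-=\g^Y_{\ge2}$. The index of $x$ is $84+4=88$.
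\end{proof}

By Lemmas \ref{L:WF} and \ref{L:split}, $G'=G'_x$ is split at almost all places, so it is an inner form. Its Lie algebra contains a rational regular nilpotent element. Hence $G'\cong\SL_3$ over $k$.

We now change notation. Write $x=f+y$ and $Y=h+Z$ according to $\mathfrak e_6+\mathfrak{sl}_3$, so that $f$ has type $E_6(a_1)$. We have
\[ \g=\mathfrak e_6\oplus\mathfrak{sl}_3\oplus(27\otimes3)\oplus(27^*\otimes3^*), \]
and $f$ has Jordan blocks $13,9,5$ on $27$. So $h$ is even and $\g'=\mathfrak{sl}_3$. Let $U=\exp\g^h_{\ge2}$. The \emph{descent} of $\cE$ is the space of functions
\[ g\mapsto\int_{U(k)\backslash U(\A)}\varphi(ug)\psi_f(u)^{-1}du\qquad(g\in\SL_3(\A),\ \varphi\in\cE). \]
It is nonzero. Indeed, $y$ is admissible for $t<1$, and $\fk_t=0$ for $t<5/2$. So Lemmas \ref{L:b6} and \ref{L:exch}(i) show that $\cE$ supports $(\fv_\epsilon,f+y)$, which is a Whittaker coefficient of the descent.

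\subsection{\bf Satake parameters of the descent}
Keep the triple $(e,h,f)$, but now let $Z\in\mathfrak{sl}_3$ be one of
\[ \mathrm{diag}(3,-1,-2),\qquad\mathrm{diag}(2,-1,-1),\qquad\mathrm{diag}(1,1,-2). \]
These define the three proper standard parabolic subgroups of $\SL_3$. The module $J(\fv_\epsilon)$ is the corresponding normalized Jacquet module of $D_v=(I_v)_{U,\psi_f}$.

\begin{lemma}\label{L:van}
For $t>0$ and $0\neq y'\in\fk_t^*$, the representation $I_v$ does not support $(\fr_t^+,f+y')$.
\end{lemma}

\begin{proof}
The spaces $\fk_t^*$ are spanned by vectors of $h$-weight $j\in\{4,8,12\}$ and $Z$-weight $-z$, where $z\in\{1,2,3\}$ and $t=(j+1)/z>1$. For $t>1$ we have $\n'\subset\g^{Y_t}_{>1}$, so admissibility is only a condition on weights.

Suppose that the lemma fails. Increase $t$ and apply Lemma \ref{L:exch}(i) repeatedly, adding elements of the later $\fk^*_t$ to $y'$. Stop at the first time $t_1$ at which the sum has a nonzero component $y_1$ of weight $-2$. Then $I_v$ supports $(\g^{Y_{t_1}}_{\ge2},f+y_1)$, so $f+y_1\in\cW_v$ by Lemma \ref{L:WF}.

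The nine numbers $(j+2)/z$ are distinct, and $Z$ has no common eigenvalue on $3$ and $3^*$. So $y_1$ is a pure tensor in $27\otimes3$ or in its dual. After conjugation by $\SL_3$, the element $f+y_1$ lies in a Levi subalgebra of type $E_7$, in the Slodowy slice at $f$. Its $E_7$-orbit thus has dimension greater than $118$, the dimension of $E_6(a_1)$. Those orbits are $E_7(a_3)$, $E_6$, $E_7(a_2)$, $E_7(a_1)$ and $E_7$, with indices $111$, $156$, $159$, $231$ and $399$. All exceed $88$, contrary to Lemma \ref{L:split}.
\end{proof}

With $\fk=\bigoplus_t\fk_t$, Lemma \ref{L:exch}(ii) now gives
\begin{equation}\label{E:jac}
J(\fv_\epsilon)\cong J(\fv_\infty)\otimes|\det\nolimits_\fk|^{1/2}.
\end{equation}

\begin{lemma}\label{L:sat}
Every character in the normalized Jacquet module of $D_v$ along the Borel subgroup is unramified, and $\Ad$ takes its parameter in $\PGL_3(\C)$ to the class of $c_v$.
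\end{lemma}

\begin{proof}
Take $Z=\mathrm{diag}(3,-1,-2)$. Let $\beta_1,\beta_2,\beta_3$ be roots of $\SL_3$ with sum $0$, ordered so that $Z=\sum z_i\beta_i$ with $z_1>z_2>z_3$. The weights of the torus of $\SL_3$ on $\fk$ are the $(\beta_i-\beta_j)/3$ with $i<j$, each three times. So $|\det_\fk|^{1/2}=|\beta_1-\beta_3|$. On the coroots $\beta_1,\beta_2,\beta_3$ this character has exponents $(3,0,-3)$.

The module $J(\fv_\infty)$ is obtained by taking the normalized Jacquet module of $I_v$ for the Levi subgroup of type $E_6$, and then the coinvariants attached to $f$. Apply the geometric lemma. Its terms correspond to the positions of $(\beta_1,\beta_2,\beta_3)$ relative to $M_0$ under the Weyl group. Fix a position, and let $\Phi_D\subset D_4$ and $\Phi_A\subset A_2$ be the sets of roots orthogonal to all $\beta_i$. The term is induced from the Jacquet module of $(\Theta\boxtimes1)\otimes\chi_v$ along the parabolic subgroup of $M_0$ defined by $Z$, whose Levi subgroup has roots $\Phi_D\cup\Phi_A$.

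Let $\xi$ be a constituent of this Jacquet module that contributes. The element $f$ is subregular in $\mathfrak e_6$, and induction of orbits preserves codimension. So, by Lemma \ref{L:WF}, $\WF(\xi)$ has codimension at most $2$ in its nilpotent cone. On the other hand, each maximal orbit of $\WF(\xi)$ gives a degenerate Whittaker model of $\xi$ \cite{MW1}, hence of $\Theta\boxtimes1$. By Lemma \ref{L:WF} again, $\WF(\xi)\subset\overline\cO$. The codimension is therefore at least $|\Phi_A|+d$, where $d=14,6,2,2$ for $\Phi_D$ of type $D_4,A_3,2A_1,A_2$ respectively.

The number of $\beta_i$ in $D_4\cup D_4'$ is $3$, $1$ or $0$.
\begin{itemize}
\item If all three lie in $D_4$, then $|\Phi_A|=6$. If all three lie in $D_4'$, then $\Phi_D=D_4$.
\item If exactly one lies in $D_4'$, then $\Phi_D$ has type $A_3$. If exactly one lies in $D_4$, then $\Phi_D$ has type $2A_1$. In the latter case the $D_4'$-components are $0,u',-u'$, so $\Phi_A\ne\emptyset$.
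\end{itemize}
None of these contributes. So $\beta_i=(u_i,u_i')$ with $u_i,u_i'$ of norm $1$. Then $\Phi_D$ has type $A_2$, which forces $\Phi_A=\emptyset$, and $\xi$ is not a character. We compute the three contributions to the character of $\xi$ on the coroots $\beta_i$.

The projection of $u_i'$ to the $A_2$ of $M_0$ is zero or a minuscule weight of norm $2/3$. None of the three is zero, since $\Phi_A=\emptyset$. So the projections to the plane of $T$ have norm $1/3$ and sum $0$. The weights of $T$ of norm $1/3$ are the $a_i^{\pm1}$ of \eqref{E:shape}. Hence $\chi_v$ contributes $(a_1,a_2,a_3)^{\pm1}$, in some order.

The three projections to $A_2$ are the weights of a $3$-dimensional representation, in decreasing order for $Z$. So the trivial representation contributes the exponents $(-1,0,1)$.

The projection of $Z$ to $D_4$ is $(z_1-z_2)u_1+(z_2-z_3)(-u_3)$. After making it dominant and renumbering the outer nodes, we have $u_1=\omega_2$ and $-u_3=\omega_3$, and $\Phi_D$ has base $\alpha_0,\alpha_1$. On $(\omega_2,\omega_3)$, the four exponents \eqref{E:exp} take the values $(-2,-2)$, $(-2,-2)$, $(-1,-2)$ and $(-2,-1)$. Each of the last two is alone with its central character and equals $-1$ on $\alpha_0$ and $\alpha_1$, so it belongs to a one-dimensional constituent. Hence $\Theta$ contributes $(-2,0,2)$.

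The real exponents add up to $(-3,0,3)$, which cancels $|\det_\fk|^{1/2}$ in \eqref{E:jac}. What remains is an unramified character whose parameter has root values $a_i^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:descent}]
Suppose that the descent has a nonzero constant term along a maximal parabolic subgroup. By Lemmas \ref{L:exch}(i) and \ref{L:van}, $\cE$ supports $(\fv_\infty,f)$ for the corresponding $Z$. This is a Fourier coefficient, taken on the factor $E_6$, of a constant term of $\cE$ with Levi subgroup of type $E_6+A_1$. So its restriction to the Levi subgroup $\GL_2$ of $\SL_3$ is a nonzero space of automorphic forms.

Take an irreducible subquotient and twist it by the modulus characters in \eqref{E:jac}. We obtain an automorphic representation $\tau'$ of $\GL_2$ whose unramified components are subquotients of the Jacquet modules of the $D_v$. By Lemma \ref{L:sat}, $\Psi$ has the Satake parameters of $1\boxplus\Ad(\tau')\boxplus\tau'\boxplus\tau'^\vee$. So $\Psi$ contains $1$, a contradiction.

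The descent is therefore cuspidal. It has uniform moderate growth, so it is rapidly decreasing and has nonzero projection to an irreducible cuspidal representation $\sigma'$ of $\SL_3(\A)$. For almost all $v$, the component $\sigma'_v$ is an unramified subquotient of $D_v$, so Lemma \ref{L:sat} applies to it. Finally, $\sigma'$ occurs in the restriction of a cuspidal representation $\sigma$ of $\GL_3(\A)$ \cite[Ch.~4]{HS}, and $\Psi=\Ad(\sigma)$.
\end{proof}

\section{\bf Proof of the Lifting Theorem}\label{S:end}

By \cite{La}, it suffices to find an isobaric representation $\Xi=\boxplus\nu_j$ of $\GL_7(\A)$ satisfying \eqref{E:ineq}. At finite places we must pass from $\preceq$ to $\le$.

\subsection{\bf A local lemma}

\begin{lemma}\label{L:up}
Let $F$ be $p$-adic, and let $\phi,\phi'$ be parameters of $G_2$ with $\std\circ\phi\preceq\std\circ\phi'$. If their infinitesimal parameter is not that of the trivial representation, then $\std\circ\phi\le\std\circ\phi'$.
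\end{lemma}

\begin{proof}
Assume $\phi\ne\phi'$. The squared norm of the infinitesimal parameter is $\|\std\circ\phi\|^2$ plus a fixed positive multiple of the Dynkin index of the monodromy. So the monodromy of $\phi'$ has larger index than that of $\phi$. If $\phi$ has no monodromy, (O3) applies. If the monodromy of $\phi'$ is regular or subregular, then $\std\circ\phi'$ is bounded, hence generic, and (O3) applies again.

Otherwise the two monodromies are a long and a short root vector. With $S_d$ the $d$-dimensional representation of Deligne's $\SL_2$, we then have
\[ \std\circ\phi=(\tau\otimes S_2)\oplus\mathrm{Sym}^2\tau,\qquad\std\circ\phi'=(\tau'\otimes S_2)\oplus S_3 \]
for some $\tau,\tau':W_F\to\SL_2(\C)$. The common infinitesimal parameter contains $|\cdot|$. So $\tau=\mu\oplus\mu^{-1}$, where either $\mu=|\cdot|^{3/2}$ or $\mu^2=|\cdot|$. The first case is the excluded one. In the second, $\mathrm{Sym}^2\tau=|\cdot|\oplus1\oplus|\cdot|^{-1}\le S_3$, and comparison of infinitesimal parameters gives $\tau'=\tau$.
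\end{proof}

\subsection{\bf Cuspidal representations}
Let $\Pi$ be cuspidal, and let $\Psi$ be as in Proposition \ref{P:GL8}. We show that $\Psi=1\boxplus\Xi$ for some $\Xi$. By (O1) this gives $\phi_{\Xi_v}\preceq\std\circ\phi_{\Pi_v}$ for all $v$, which is \eqref{E:ineq} at the archimedean places. We treat the finite places along the way.

\medskip
\noindent\underline{Case (i)}: $\Psi$ is generic. Lemma \ref{L:notadj} and Proposition \ref{P:descent} together show that $\Psi$ contains $1$. At a finite place $\Xi_v$ is generic, so $\std\circ\phi_{\Pi_v}\le\phi_{\Xi_v}$ by (O3). The two parameters are therefore equal.

\medskip
\noindent\underline{Case (ii)}: $\Psi=\boxplus\mu_i[d_i]$ is not generic. The $d_i$, each repeated $\deg\mu_i$ times, form an orthogonal partition of $8$. The Satake eigenvalues of $\mu_i$ have absolute value strictly between $q_v^{-1/2}$ and $q_v^{1/2}$ \cite{JS}. Comparing with \eqref{E:shape}, the partitions $(4^2)$ and $(2^4)$ give no eigenvalue $1$, while $(5,1^3)$ and $(3,1^5)$ violate $a_1a_2a_3=1$.

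For $(7,1)$, $(5,3)$ and $(3,2^2,1)$, six eigenvalues differ from $1$. The other two are the values of two Hecke characters, which must be trivial. The partition $(5,3)$ is then excluded by \eqref{E:53}. The others give $\Xi=1[7]$ and $\Xi=\tau[2]\boxplus1[3]$, where $\tau$ has degree $2$ and trivial central character.

For $(2^2,1^4)$ and $(3^2,1^2)$ we have $\Psi=\tau|\cdot|^\kappa\boxplus\tau|\cdot|^{-\kappa}\boxplus B$, with $\kappa=1/2$ and $\kappa=1$ respectively. Here $\tau$ and $B$ are sums of unitary cuspidal representations, of degrees $2$ and $4$. If $\tau_v$ has eigenvalues $b_1,b_2$, then by \eqref{E:shape} those of $B_v$ are $1,1,b,b^{-1}$, with $b=b_1/b_2$ or $b=b_1b_2q_v^{2\kappa}$. The second value is too large. Hence $B=1\boxplus\Ad(\tau)$.

It remains to check \eqref{E:ineq} at finite $v$. If $\Xi=1[7]$, there is no monodromy and (O3) applies. The same is true if $\kappa=1$, since $\tau$ is then orthogonal. Otherwise $\Xi$ is $\tau[2]\boxplus1[3]$ or $\tau[2]\boxplus\Ad(\tau)$, with $\omega_\tau=1$. Then $\phi_{\Xi_v}$ factors through $\SO_4(\C)\subset G_2(\C)$, and its infinitesimal parameter has exponents at most $1$. So Lemma \ref{L:up} applies.

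\subsection{\bf Noncuspidal representations}
If $\Pi$ is not cuspidal, then $G$ is split and $\Pi$ is a constituent of the representation induced from a cuspidal representation $\tau$ of $\GL_2$ or of the torus \cite{La}. By \cite{GJ} and the formulas in \cite[\S2.5]{GS1}, there is an isobaric $\Xi$ with $\phi_{\Xi_v}=\std\circ\phi_{\tau_v}$ for all $v$. Lemma \ref{L:std} gives $\phi_{\Xi_v}\preceq\std\circ\phi_{\Pi_v}$.

By (O3) and Lemma \ref{L:up}, only one case remains: $v$ is finite, $\tau_v$ is a twist of the Steinberg representation, and the infinitesimal parameter is that of the trivial representation. The induced representation then has two constituents \cite[X.4]{BW}. One is the Langlands constituent, with parameter $\phi_{\tau_v}$. The other is the Steinberg representation, whose lift is generic. Both satisfy \eqref{E:ineq}. This proves Theorem \ref{T:lift}, and with it Theorem \ref{T:gamma}. \qed

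\section{\bf Adjoint $\gamma$-factors}

For a character $\chi$ of $F^\times$, Gan and Savin also define
\[ \gamma(s,\pi,\Ad\times\chi,\psi)=\gamma(s,\Lif(\pi),\wedge^2\times\chi,\psi)/\gamma(s,\Lif(\pi)\times\chi,\psi). \]
Their restrictions can be removed here as well.

\begin{thm}
Let $\Pi$ be an irreducible automorphic representation of $G(\A)$ and $\chi$ a Hecke character, and take $\psi$ and $S$ as in Theorem \ref{T:gamma}. Then $L^S(s,\Pi,\Ad\times\chi)$ is meromorphic on $\C$, and
\[ L^S(s,\Pi,\Ad\times\chi)=\prod_{v\in S}\gamma(s,\Pi_v,\Ad\times\chi_v,\psi_v)\cdot L^S(1-s,\Pi,\Ad\times\chi^{-1}). \]
\end{thm}

\begin{proof}
By \eqref{E:ineq}, the representations $\Lif(\Pi_v)$ and $\boxplus_j\nu_{j,v}$ have the same twisted standard and exterior square $\gamma$-factors. At finite places this is because their cuspidal supports agree, and at archimedean places it is (O2). Since $\wedge^2\std=\Ad\oplus\std$, the theorem follows from the functional equations \cite{Sh} of $L^S(s,\nu_j,\wedge^2\times\chi)$, $L^S(s,\nu_i\times\nu_j\chi)$ and $L^S(s,\nu_j\times\chi)$.
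\end{proof}

\end{document}
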